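# Dispersive estimates for scaling-critical potentials of optimal regularity in all dimensions $n\ge4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Goldberg and Visan showed that in dimension $n\ge4$ the $L^1\to L^\infty$ dispersive estimate for $-\Delta+V$ can fail if $V$ has fewer than $(n-3)/2$ derivatives. That $(n-3)/2$ derivatives suffice was known for $n=5,7$. We prove it for every $n\ge4$, for potentials of arbitrary size in a scale-invariant class. The class also contains symbols decaying like $|x|^{-2-\varepsilon}$. The same proof gives the dispersive estimate for the wave equation.

## 1. Introduction

Let $H=-\Delta+V$ on $\mathbb R^n$, with $n\ge4$ and $V$ real. We study the estimate
$$\|e^{-itH}P_{ac}\|_{L^1\to L^\infty}\le C|t|^{-n/2},\qquad t\ne0. \tag{1}$$
Throughout,
$$\alpha=\tfrac{n-3}2,\qquad \gamma=\tfrac{n-1}2,\qquad p=\tfrac{2n}{n+1},\qquad q=\tfrac{2(n+1)}{n+3}.$$
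We write $V\in\mathcal C^s_\beta$ if $\|V\|_{C^s(B(x,1))}\lesssim\langle x\rangle^{-\beta}$. Zero is called *regular* (neither an eigenvalue nor a resonance) if $-\Delta u+Vu=0$ has no nonzero solution in $L^{2n/(n-2)}$.

### Previous results

In dimension three, Beceanu and Goldberg [BG] proved (1) for a scale-invariant class of potentials with no smoothness. For $n\ge4$, Goldberg and Visan [GV] constructed, for each $s<\alpha$, a compactly supported $V\in C^s$ for which (1) fails. When zero is regular, (1) was known under each of the following hypotheses.

- **All $n$:** $\hat V\in L^1$ and $|V|\lesssim\langle x\rangle^{-\beta}$ with $\beta>n-1$. This is due to Journé, Soffer and Sogge [JSS], with the decay improved by Moulin and Vodev [MV].
- **All $n$:** the hypotheses of the wave operator theorems of Yajima and Finco–Yajima [Y, FY]. In Hölder terms these require $s>\frac{n-2}2-\frac1{n-1}$ derivatives and $|V|\lesssim\langle x\rangle^{-n-2-\varepsilon}$; see [CCV2].
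- **$n=4,5$:** $V\in\mathcal C^s_\beta$ with $s>\alpha$, and $\beta>3$, respectively $\beta>5$ (Cardoso, Cuevas and Vodev [CCV1]).
- **$n=5,7$:** $V\in\mathcal C^\alpha_\beta$ with $\beta>3$, respectively $\beta>8$, and $|V|\lesssim\langle x\rangle^{-(3n+5)/2-\varepsilon}$ (Erdoğan and Green [EG]).

It was conjectured that $C^\alpha$ regularity with suitable decay suffices in every dimension; see [MV, CCV2]. To our knowledge this was open for all even $n$ and all odd $n\ge9$, and (1) was not known for any scale-invariant space of large potentials with $n\ge4$. For the wave equation, Cardoso and Vodev [CV] treated $C^\alpha$ potentials for $4\le n\le7$.

### New results

Fix a real $\varphi\in C_c^\infty((\frac12,2))$ with $\sum_{k\in2^{\mathbb Z}}\varphi(\cdot/k)=1$ on $(0,\infty)$, and put $V_k=\varphi(|D|/k)V$. The letters $k,N$ always denote dyadic numbers. Call a real $V\in L^{n/2}$ *admissible* if
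$$W:=\sup_k k^\alpha|V_k|\ \in\ L^{p,1}(\mathbb R^n).$$
The Lorentz norm $\|W\|_{p,1}$ is invariant under translations and under $V\mapsto N^2V(N\,\cdot)$.

**Theorem 1.** *Let $n\ge4$, let $V$ be admissible, and let zero be regular. Then (1) holds. Moreover, uniformly in $N$ and $t$,*
$$\|e^{it\sqrt H}\varphi(\sqrt H/N)P_{ac}\|_{L^1\to L^\infty}\le CN^n(1+N|t|)^{-\frac{n-1}2}. \tag{2}$$
*With no assumption at zero, (2) holds for $N\ge N_0$, for any fixed $N_0>0$, and (1) holds with $P_{ac}$ replaced by $\Psi(H)$, for any smooth $\Psi$ supported in $(0,\infty)$ and equal to $1$ near $+\infty$.*

**Corollary 2.** *Theorem 1 applies to real potentials satisfying any one of the following conditions.*

1. *$V\in\mathcal C^{(n-3)/2}_\beta$ with $\beta>\frac{n+1}2$.*
2. *$|\partial^aV|\lesssim\langle x\rangle^{-2-\varepsilon-|a|}$ for $|a|\le\lceil\alpha\rceil$ and some $\varepsilon>0$.*
3. *$V\in L^{n/2}$ and $|D|^{\alpha}V\in L^{p,1}$.*

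*Proof.* Let $\mathsf M$ be the Hardy–Littlewood maximal operator. We have $\langle x\rangle^{-\beta}\in L^{p,1}$ for $\beta>\frac{n+1}2=2+\alpha$, and $\mathsf M\langle x\rangle^{-\beta}\lesssim\langle x\rangle^{-\beta}$ for $0<\beta<n$.

In case 1 we may assume $\beta<n$. For $k\le1$ use $|V_k|\lesssim\mathsf MV$. For $k\ge1$, Taylor's formula and the vanishing moments of the kernel of $\varphi(|D|)$ give $|V_k|\lesssim k^{-\alpha}\langle x\rangle^{-\beta}$.

In case 2 take $\varepsilon$ small and $j=\lceil\alpha\rceil$. Then $|V_k|\lesssim\min(\mathsf MV,k^{-j}\mathsf M\nabla^jV)$, so $W\lesssim\langle x\rangle^{-2-\alpha-\varepsilon}$. In case 3, $W\lesssim\mathsf M(|D|^\alpha V)$. ∎

Case 1 settles the conjecture, and its regularity is optimal by [GV]. It also lowers the decay required of $V$ for $n=5,7$ from $(3n+5)/2$ to $(n+1)/2$. Our condition does not contain the Fourier-type conditions of [JSS, Y], which are of a different nature.

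### Method

We follow the idea that Kostenko, Teschl and Toloza [KTT] used for radial operators on the half-line. Each factor of the Born series is written as the Fourier transform, in the spectral parameter, of a measure whose total variation is controlled by scaling. Products become convolutions, and van der Corput's lemma is applied only at the end. Related arguments in dimension three appear in [RS, BG].

For $n\ge4$, each free resolvent at frequency $N$ costs a factor $N^\alpha$. The pieces $V_k$ with $k\gtrsim N$ pay for this directly. The pieces with $k\ll N$ do not, but they deflect a wave only by an angle $k/N$. We therefore localize the measures to cones and prove a conical version of the "3G inequality" of potential theory. The angular localization is the parabolic one familiar from [SSS]. Splitting each Born term along a well-chosen binary tree then gains a factor $(k/N)^\epsilon$ at every vertex (Sections 4 and 5). The rest of $V$ is handled by local inversion, as in Wiener's lemma (Section 6).

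## 2. Preliminaries

Through Section 5, implicit constants depend only on $n$, $\|W\|_{p,1}$ and fixed cutoffs. Kernel bounds hold almost everywhere, and suprema of kernels are essential suprema.

Let $R_0(\lambda)=(-\Delta-\lambda^2-i0)^{-1}$ and $R_V(\lambda)=(H-\lambda^2-i0)^{-1}$ for $\lambda>0$. We use two known results.

**(F1)** [KRS] $\|R_0(\lambda)\|_{L^q\to L^{q'}}\lesssim\lambda^{-2/(n+1)}$.

**(F2)** ([M, §§1–3], building on [IJ, IS].) Let $V\in L^{n/2}$ be real. For every $\lambda>0$, the operator $I+R_0(\lambda)V$ is invertible on $Y=L^{2n/(n-2),2}$, and $R_V(\lambda)=(I+R_0(\lambda)V)^{-1}R_0(\lambda)$. Also $P_{ac}=1_{(0,\infty)}(H)$, and for $\Phi\in C_c((0,\infty))$,
$$\Phi(\sqrt H)P_{ac}=\frac2\pi\int_0^\infty\Phi(\lambda)\operatorname{Im}R_V(\lambda)\,\lambda\,d\lambda \tag{3}$$
as forms on $C_c^\infty$.

Note that $L^{q'}\cap L^\infty\subset Y$.

Bernstein's inequality and $|V_k|\le k^{-\alpha}W$ give
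$$\|V_k\|_\infty\lesssim k^2,\qquad\|V_k\|_{(n+1)/2}\lesssim k^{2/(n+1)}. \tag{4}$$
Put $U=\sum_k|V_k|$. By frequency localization, $|V_k|\lesssim k^{n-\alpha}\langle k\,\cdot\rangle^{-2n}*W$. Hence $U\lesssim|\cdot|^{\alpha-n}*W$, and fractional integration gives $\|U\|_{n/2,1}\lesssim1$. Define
$$h(z,y)=\frac{U(z)}{|z-y|^{n-2}}+\frac{W(z)}{|z-y|^{\gamma}},\qquad \Lambda(u)=\min(u,u^{-1}),$$
$$c(S)=\sup_y\int\Lambda\big(|z-y|/S\big)\,h(z,y)\,dz .$$

If $f^*$ is the decreasing rearrangement of $f$, then $\sum_{r\in2^{\mathbb Z}}r^{-n/a'}\int_0^{Cr^n}f^*\lesssim\|f\|_{a,1}$. Taking $a=n/2$ and $a=p$ gives
$$\sum_{r\in2^{\mathbb Z}}\sup_y\int_{r\le|z-y|<2r}h(z,y)\,dz\lesssim1,\qquad\text{hence}\qquad\sup_{S>0}\sum_{j\in\mathbb Z}c(2^jS)\lesssim1. \tag{5}$$

Let
$$D_\rho=\{(z,y):|z|,|y|\le\rho,\ |z-y|\ge1/\rho\},\qquad\Omega_\rho=\{z:|z|\le\rho,\ U(z)+W(z)\le\rho\}.$$
Then
$$\lim_{\rho\to\infty}\ \sup_y\int h(z,y)\big(1-1_{D_\rho}(z,y)1_{\Omega_\rho}(z)\big)dz=0. \tag{6}$$
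Indeed, the contribution of $z\notin\Omega_{\rho/2}$ tends to zero by dominated convergence in the Lorentz norms. On the remaining set, $|z-y|<1/\rho$ or $|z-y|\ge\rho/2$, and (5) applies.

## 3. A Wiener algebra of kernels

For $f(\lambda)=\int e^{i\lambda s}d\mu(s)$ and $S\ge0$, write $|f|_S=|\mu|(\{|s|\ge S\})$. Then
$$|f_1f_2|_0\le|f_1|_0|f_2|_0,\qquad|f_1f_2|_S\le|f_1|_{S/2}|f_2|_0+|f_1|_0|f_2|_{S/2}. \tag{7}$$
We consider kernels $A(\lambda;x,y)$ of this form in $\lambda$, so that $|A|_S$ is a nonnegative function of $(x,y)$. All our measures are an atom at $0$ plus a density, both jointly measurable in all variables. The product $AQB$ is the kernel $\int A(\lambda;x,z)Q(z)B(\lambda;z,y)\,dz$.

Fix $N$. With $v=x-y$, define
$$g=|v|^{2-n}+N^\alpha|v|^{-\gamma},\qquad g^\circ=\min(g,N^{n-2}),$$
$$\tau_S=N^\alpha S^{-\gamma}\Big(\frac1{NS}+\Lambda\big(|v|/S\big)+c(S)\Big).$$
Note that $(NS)^{-\gamma-1}g^\circ\le\tau_S$, and that $\tau_{S/a}\le a^{\gamma+1}\tau_S$ for $a\ge1$.

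Let $\|A\|_\bullet$ and $\|A\|_\circ$ be the least constants such that, for all $S>0$,
$$|A|_0\le\|A\|_\bullet\,g,\qquad|A|_S\le\|A\|_\bullet\big(\tau_S+(NS)^{-\gamma-1}g\big),$$
$$|A|_0\le\|A\|_\circ\,g^\circ,\qquad|A|_S\le\|A\|_\circ\,\tau_S .$$
Let $X=X_N$ be the Banach space with norm
$$\|A\|_X=\|A\|_\bullet+\|\operatorname{Im}A\|_\circ,$$
where the imaginary part is taken pointwise. By (7), multiplication by $f(\lambda/N)$, with $f$ real and Schwartz, is bounded on $X_N$ uniformly in $N$.

We also use the Schur norm
$$[A]_Q=\max\Big(\sup_y\int|Q(z)|\,|A|_0(z,y)\,dz,\ \sup_x\int|A|_0(x,z)\,|Q(z)|\,dz\Big).$$
It satisfies $[AQB]_Q\le[A]_Q[B]_Q$.

**Lemma 3.** *Let $Q$ be real, with $|Q|\le a\min(U,N^{-\alpha}W)$.*

*(a) $\|AQB\|_X\lesssim a\|A\|_X\|B\|_X$.*

*(b) If $[E]_Q\le\frac12$, then $\sum_{m\ge0}\|E(QE)^m\|_X$ is bounded in terms of $a$ and $\|E\|_X$, uniformly in $N$.*

*Proof.* (a) We have $|Q(z)|g(z-y)\le a\,h(z,y)$. One of $|x-z|$, $|z-y|$ is at least $|x-y|/2$. So (5) gives, as kernels,
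$$g|Q|g\lesssim ag,\qquad g^\circ|Q|g\lesssim ag^\circ .$$
We also have $\tau_S|Q|g\lesssim a\tau_S$. For this it suffices to show
$$\int\Lambda(|x-z|/S)\,h(z,y)\,dz\lesssim c(S)+\Lambda(|x-y|/S).$$
Where $|x-z|\le2|z-y|$ we have $h(z,y)\lesssim h(z,x)$, which gives the first term. Elsewhere $|x-z|\sim|x-y|$, which gives the second.

These inequalities, their transposes and (7) yield
$$\|AQB\|_\bullet\lesssim a\|A\|_\bullet\|B\|_\bullet,\qquad\|AQB\|_\circ\lesssim a\min\big(\|A\|_\circ\|B\|_\bullet,\ \|A\|_\bullet\|B\|_\circ\big). \tag{8}$$
Now use $\operatorname{Im}(AQB)=(\operatorname{Im}A)QB+\bar AQ\operatorname{Im}B$.

(b) Let $e_m=|E|_0(|Q||E|_0)^m$. One of the $m+1$ steps from $x$ to $y$ has length at least $|x-y|/(m+1)$. Bound that factor pointwise, and integrate the others using $[E]_Q\le\frac12$. This gives
$$e_m\le\|E\|_\bullet(m+1)^{n-1}2^{-m}g .$$
As in (7), with empty blocks omitted,
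$$|E(QE)^m|_S\le\sum_{j=0}^me_{j-1}|Q|\,|E|_{S/(m+1)}\,|Q|e_{m-j-1}.$$
Applying the kernel inequalities from (a) twice gives $\|E(QE)^m\|_\bullet\le C(m+1)^C2^{-m}$. Finally,
$$\operatorname{Im}\big(E(QE)^m\big)=\sum_{j=0}^m(\bar EQ)^j(\operatorname{Im}E)(QE)^{m-j}.$$
Two applications of (8) give a bound of the same form for its $\circ$-norm. ∎

## 4. Small-angle scattering

In this section $N=1$, $M=4n$ and $\epsilon=2/(n+2)$. Fix a unit vector $e$ and put
$$d(v)=(|v|-2v\cdot e)_+ .$$
This function is subadditive and vanishes on a cone around $e$.

For $0<\theta\le1$ and $\omega\in S^{n-1}$, let $\ell=\ell_\theta(v)=\theta^{-2}+|v|$ and $v^\perp=v-(v\cdot\omega)\omega$. Define $G=G_{\theta,\omega}=1/w$, where
$$w(v)=\ell^\gamma+\ell^\gamma\Big(\frac{|v^\perp|}{\theta\ell}\Big)^M+\theta^{-2\gamma}\Big(\frac{d(v)}{\sqrt\ell}\Big)^M. \tag{9}$$
The second term confines $G$ to a cone of aperture $\theta$, and the third suppresses backward propagation. Changing $\theta$ by a bounded factor changes $\ell$ and $G$ by bounded factors.

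For $f(\lambda)=\int e^{i\lambda s}d\mu(s)$, put
$$\mathcal M_\ell(f)=\int(1+|s|/\ell)^n\,d|\mu|(s).$$
If $v=v_1+v_2$ and $\kappa=(\ell(v_1)+\ell(v_2))/\ell(v)$, then $\kappa\ge1$ and
$$\mathcal M_{\ell(v)}(f_1f_2)\le\kappa^n\,\mathcal M_{\ell(v_1)}(f_1)\,\mathcal M_{\ell(v_2)}(f_2). \tag{10}$$

**Lemma 4 (conical 3G inequality).** *Let $k\le1$, $v=x-y$, $v_1=x-z$, $v_2=z-y$, and*
$$J=\int\kappa^nG(v_1)\,|V_k(z)|\,G(v_2)\,dz .$$
*Then $J\lesssim k^{1/2}(\theta/k)^{(n-2)/2}G(v)$. If $|v|\le\theta^{-2}$, then also $J\lesssim k^\epsilon G(v)$.*

*Proof.* We first show
$$\kappa^{2n}w(v)\lesssim w(v_1)+w(v_2). \tag{11}$$
Let $L=\max_i\ell(v_i)$. If $L\le4\ell(v)$, then $\kappa\le8$. In this case (11) follows from the subadditivity of $\ell$, $|v^\perp|$ and $d$, because $\ell$ appears with a negative power in the last two terms of (9).

If $L>4\ell(v)$, then
$$d(v_1)+d(v_2)\ge|v_1|+|v_2|-2|v|\ge L-2\ell(v)\ge L/2 .$$
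So $w(v_1)+w(v_2)\gtrsim\theta^{-2\gamma}L^{M/2}$. On the other hand, $\theta^2\ell\ge1$ implies $w(v)\lesssim\theta^{-2\gamma}\ell(v)^{M/2}$. Since $M/2=2n$, this proves (11). Consequently
$$J\lesssim G(v)\int\kappa^{-n}\big(G(v_1)+G(v_2)\big)|V_k(z)|\,dz. \tag{12}$$

Integrating over dyadic shells, using the first two terms of (9), gives
$$\int_{\ell(u)\le r}G(u)\,du\lesssim\theta^{n-1}r^{n-\gamma}. \tag{13}$$
Since $\{G>t\}\subset\{\ell<t^{-1/\gamma}\}$, Chebyshev's inequality gives $|\{G>t\}|\lesssim\theta^{n-1}t^{-n/\gamma}$. Now $p'=n/\gamma$ and $(n-1)/p'=\alpha+1/p>\alpha+\frac12$. Hence $\|G\|_{p',\infty}\lesssim\theta^{\alpha+1/2}$. By Hölder's inequality, the integral in (12) is
$$\lesssim k^{-\alpha}\theta^{\alpha+1/2}=k^{1/2}(\theta/k)^{(n-2)/2}.$$

If $|v|\le\theta^{-2}$, then $\kappa\ge\theta^2\ell(v_i)/2$. By (4) and (13), the integral in (12) is also
$$\lesssim k^2\int(\theta^2\ell(u))^{-n}G(u)\,du\lesssim(k/\theta)^2 .$$
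Use this bound if $\theta/k\ge k^{-\epsilon/2}$, and the previous one otherwise. Both give $k^\epsilon$. ∎

**Lemma 5 (merging cones).** *Let $\theta'\le\theta$ and $|v|\ge\theta'^{-2}$. If $\omega'$ ranges over a $\theta'$-separated subset of $\{|\omega'-\omega|\le4\theta\}$, then $\sum_{\omega'}G_{\theta',\omega'}(v)\lesssim G_{\theta,\omega}(v)$.*

*Proof.* Here $\ell_{\theta'}(v)\sim\ell_\theta(v)\sim|v|$, and the sum has $O((\theta/\theta')^{n-1})$ terms. We bound it by the reciprocal of each term of (9).

First, the sum is
$$\lesssim|v|^{-\gamma}\sum_{\omega'}\big(1+\operatorname{dist}(\omega',\pm v/|v|)/\theta'\big)^{-M}\lesssim|v|^{-\gamma}.$$
This also handles the second term if $|v^\perp|\le16\theta|v|$. Otherwise the component of $v$ orthogonal to each $\omega'$ has length at least $|v^\perp|/2$. The sum is then
$$\lesssim(\theta/\theta')^{n-1}|v|^{-\gamma}\big(\theta'|v|/|v^\perp|\big)^M\le|v|^{-\gamma}\big(\theta|v|/|v^\perp|\big)^M .$$
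For the third term, use $(\theta/\theta')^{n-1}\theta'^{2\gamma}=\theta^{2\gamma}$. ∎

Fix $\chi\in C_c^\infty((\frac14,4))$ with $0\le\chi\le1$ and $\chi=1$ on $[\frac12,2]$. Fix real $\psi_0,\psi_1,\psi_2\in C_c^\infty((\frac12,2))$ with $\psi_0=1$ near $1$ and $\psi_{i+1}=1$ near $\operatorname{supp}\psi_i$. Let $a_e\in C^\infty(S^{n-1})$ be supported in $|\zeta-e|\le\frac1{10}$ and equal to $1$ on $|\zeta-e|\le\frac1{20}$. Each occurrence of $T$ below denotes either one of the two Fourier multipliers
$$\frac{\chi(\lambda)\,\psi_i(|\xi|/\lambda)\,a_e(\xi/|\xi|)}{|\xi|^2-\lambda^2-i0},\qquad i=1,2 .$$

A *$(\theta,\omega)$-bump* is a smooth function $b$ on $S^{n-1}$, supported in $|\zeta-\omega|\le2\theta$, whose derivatives of order $j\le M$ are bounded by $\theta^{-j}$. We write $b(D)$ for the multiplier $b(\xi/|\xi|)$.

**Lemma 6.** *For every $(\theta,\omega)$-bump $b$, we have $\mathcal M_{\ell(v)}\big((b(D)T)(\cdot\,;x,y)\big)\lesssim G_{\theta,\omega}(v)$.*

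*Proof.* In polar coordinates the kernel is
$$f(\lambda)=\chi(\lambda)\lambda^{n-2}\int_{S^{n-1}}(ba_e)(\zeta)\,F_0(\lambda v\cdot\zeta)\,d\zeta,$$
where, with $\psi=\psi_1$ or $\psi_2$,
$$F_j(u)=(2\pi)^{-n}\int\frac{e^{iru}\,\psi(r)\,r^{n-1}}{(ir)^j(r^2-1-i0)}\,dr .$$
We have $F_j'=F_{j-1}$. Moreover $F_j(u)=e^{iu}H_j(u)$, where $H_j$ is the convolution of a Schwartz function with $1_{(0,\infty)}$. Thus $H_j(\lambda u)$ and its $\lambda$-derivatives are $O(\langle u_-\rangle^{-M})$ on $\operatorname{supp}\chi$, where $u_-=\max(-u,0)$. The factor $e^{i\lambda u}$ only translates the measure. Hence
$$\mathcal M_\ell\big(\chi(\lambda)\lambda^{n-2-j}F_j(\lambda u)\big)\lesssim\langle u_-\rangle^{-M}\qquad(|u|\le\ell,\ 0\le j\le M). \tag{14}$$

Consider a piece of the amplitude $ba_e$ that is smooth at scale $\vartheta$ and supported in $O(1)$ caps of radius $O(\vartheta)$. By (14) and Minkowski's inequality, it contributes $O(\vartheta^{n-1})$ to $\mathcal M_\ell(f)$.

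Suppose in addition that on its support the gradient $\nabla_\zeta(v\cdot\zeta)=v-(v\cdot\zeta)\zeta$ has length at least $\nu$, where $\nu\gtrsim\vartheta|v|$. The $j$-th derivatives of $\nabla_\zeta(v\cdot\zeta)/|\nabla_\zeta(v\cdot\zeta)|^2$ are then $O(\nu^{-1}\vartheta^{-j})$. Integrating by parts $M$ times and using (14), we see that the piece contributes
$$O\big(\vartheta^{n-1}(\vartheta\nu)^{-M}\big). \tag{15}$$

On $\operatorname{supp}b$ the gradient differs from $v^\perp$ by at most $4\theta|v|$. There are three cases.

- If $|v^\perp|\ge8\theta\ell$, then (15) gives $\mathcal M_\ell(f)\lesssim\theta^{n-1}(\theta|v^\perp|)^{-M}\le\ell^{-\gamma}(|v^\perp|/\theta\ell)^{-M}$.
- If $|v^\perp|<8\theta\ell$ and $|v|\le\theta^{-2}$, then $\mathcal M_\ell(f)\lesssim\theta^{n-1}\sim\ell^{-\gamma}$.
- If $|v^\perp|<8\theta\ell$ and $|v|>\theta^{-2}$, then $\sin\angle(v,\zeta)\le20\theta$ on $\operatorname{supp}b$. Decompose the amplitude into a piece with $\sin\angle(v,\zeta)\lesssim|v|^{-1/2}$ and pieces with $\sin\angle(v,\zeta)\sim\vartheta=2^j|v|^{-1/2}\lesssim\theta$. Using (15) with $\nu\sim\vartheta|v|$ gives $\mathcal M_\ell(f)\lesssim|v|^{-\gamma}\sum_{j\ge0}2^{j(n-1-2M)}\lesssim\ell^{-\gamma}$.

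This accounts for the first two terms of (9).

For the third term, suppose $d(v)>0$, that is, $v\cdot e<|v|/2$. If $|v\cdot e|\le|v|/2$, the gradient has length at least $\frac45|v|$ on $\operatorname{supp}a_e$, and we use (15). Otherwise $v\cdot\zeta\le-\frac25|v|$ there, and we use (14). In both cases $\mathcal M_\ell(f)\lesssim\theta^{2\gamma}(\theta|v|)^{-M}$. This suffices, since $d(v)/\sqrt\ell\le3\theta|v|$. ∎

For a sequence $\mathbf k=(k_1,\dots,k_m)$ with all $k_j\le1$, let $\sigma=\sum_jk_j$. Define $\Pi(\emptyset)=1$ and
$$\Pi(\mathbf k)=\min_{1\le j\le m}\ k_j^\epsilon\,(\sigma/k_j)^n\ \Pi(k_1,\dots,k_{j-1})\,\Pi(k_{j+1},\dots,k_m). \tag{16}$$

**Lemma 7.** $\ \prod_jk_j^\epsilon\le\Pi(\mathbf k)\le4^{nm}\prod_jk_j^\epsilon$.

*Proof.* Write $\Pi(\mathbf k)=r(\mathbf k)^n\prod k_j^\epsilon$. Clearly $r\ge1$. We show by induction that $r(\mathbf k)\le\mathsf C_m$, where $\mathsf C_m\le4^m$ is the $m$-th Catalan number. By (16) and the induction hypothesis, $r(\mathbf k)\,k_j/\sigma\le\mathsf C_{j-1}\mathsf C_{m-j}$ for every $j$. Summing over $j$ gives $r(\mathbf k)\le\mathsf C_m$. ∎

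The chains below are absolutely convergent integrals, by the proof of Lemma 3. For fixed $\lambda$ and $x$, a partial chain ending in a factor $V_k$ is an integrable function of its last variable. This justifies the usual manipulations of Fourier supports. Multiplication by $V_k$ moves a Fourier support by at most $2k$.

**Proposition 8.** *There is a constant $C_1$ with the following property. Let $\mathcal T=TV_{k_1}T\cdots V_{k_m}T$. Then for every $(\theta,\omega)$-bump $b$ with $\theta\ge\min(\sigma,1)$,*
$$\mathcal M_{\ell_\theta(v)}\big((b(D)\mathcal T)(\cdot\,;x,y)\big)\le C_1^{2m+1}\,\Pi(\mathbf k)\,G_{\theta,\omega}(v).$$

*Proof.* We use induction on $m$. The case $m=0$ is Lemma 6. Let $m\ge1$ and fix $x,y$. It suffices to prove the bound with $CC_1^{2m}$ in place of $C_1^{2m+1}$, where $C$ is independent of $m$ and $C_1$.

*Reduction.* Let $\theta'=\max(\sigma,|v|^{-1/2})$. If $\theta'<\theta$, use a partition of unity to split $b$ into bounded multiples of $(\theta',\omega')$-bumps, with the $\omega'$ as in Lemma 5. Since $\ell_{\theta'}(v)\sim\ell_\theta(v)$, that lemma reduces the estimate at $(x,y)$ to the one for these smaller bumps. So we may assume
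$$\theta\le\sigma\qquad\text{or}\qquad|v|\le\theta^{-2}. \tag{17}$$

*Splitting.* Let $j$ attain the minimum in (16). Write $\mathcal T=\mathcal T_-V_{k_j}\mathcal T_+$, with corresponding sequences $\mathbf k_-$ and $\mathbf k_+$.

Put $\tilde\theta=\min(1,36\theta)$. If $\tilde\theta=1$, let $\tilde b=1$. Otherwise let $\tilde b$ be a bounded multiple of a $(\tilde\theta,\omega)$-bump that equals $1$ on $|\zeta-\omega|\le35\theta$. In the latter case $\sigma\le\theta$.

The first factor $T$ has frequencies $|\xi|\ge\frac18$. The potentials move a frequency by at most $2\sigma$ in total, and hence move its direction by at most $32\sigma$. Therefore
$$b(D)\mathcal T=\big(b(D)\mathcal T_-\big)\,V_{k_j}\,\big(\tilde b(D)\mathcal T_+\big).$$
The induction hypothesis applies to both brackets. By (10), the quantity to be estimated is at most $CC_1^{2m}\Pi(\mathbf k_-)\Pi(\mathbf k_+)J$, with $J$ as in Lemma 4 for $k=k_j$. In either case of (17), that lemma gives
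$$J\lesssim k_j^\epsilon(\sigma/k_j)^n\,G_{\theta,\omega}(v).$$
By the choice of $j$, this closes the induction. ∎

## 5. The slowly varying part of the potential

Let $R_\chi=\chi(\lambda/N)R_0(\lambda)$.

**Proposition 9.** *For $m\ge0$ and $k_1,\dots,k_m\le N$,*
$$\|R_\chi V_{k_1}R_\chi\cdots V_{k_m}R_\chi\|_{X_N}\le C^{m+1}\prod_{j=1}^m(k_j/N)^\epsilon .$$

*Proof.* Replacing $V$ by $N^{-2}V(\cdot/N)$ preserves $\|W\|_{p,1}$ and replaces $c(S)$ by $c(S/N)$. So we may assume $N=1$. Call the chain $\mathcal D$. By Lemma 7 it suffices to prove
$$\|\mathcal D\|_X\le C_2^{2m+1}\Pi(\mathbf k).$$
Let $c_0>0$ be small, depending only on the cutoffs.

*Case $\sigma\le c_0$.* This includes $m=0$. Take a finite smooth partition of unity $1=\sum_eb_e$ on the sphere, with $b_e$ supported in $|\zeta-e|\le\frac1{40}$. Insert
$$1=(1-\psi_1)(|D|/\lambda)+\sum_e\psi_1(|D|/\lambda)\,b_e(D)$$
on the left of $\mathcal D$.

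Frequencies move by at most $2c_0$ along the chain. So the term indexed by $e$ equals $b_e(D)\mathcal T$, with $\psi_1$ in the first factor $T$ and $\psi_2$ in the others. Apply Proposition 8 with $\theta=1$, so that $\ell=1+|v|$. Up to the factor $CC_1^{2m+1}\Pi(\mathbf k)$, the total variation is at most $\ell^{-\gamma}\lesssim g^\circ$. Up to the same factor, the tail beyond $S$ is at most
$$\ell^{-\gamma}(1+S/\ell)^{-n}\le S^{-\gamma}\Lambda(\ell/S)\le S^{-\gamma}\big(\Lambda(|v|/S)+S^{-1}\big)\le\tau_S .$$
This bounds the $\circ$-norm of the term, and hence its $X$-norm.

In the remaining term, each $R_\chi$ may be replaced by $R_\chi(1-\psi_i)(|D|/\lambda)$, with $i=1$ in the first factor and $i=0$ in the others. These are smooth, real, radial symbols of order $-2$. Their kernels are real and satisfy
$$\mathcal M_1\lesssim\varrho(v):=|v|^{2-n}\langle v\rangle^{-2n}.$$
We have $\varrho*\varrho\lesssim\varrho\le g$, and $\mathcal M_1$ is submultiplicative. By (4), this term is real and has $\mathcal M_1\le C^{m+1}g\prod k_j^2$. Since $n\ge\gamma+1$, its $X$-norm is at most $C^{m+1}\prod k_j^2\le C^{m+1}\Pi(\mathbf k)$.

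*Case $\sigma>c_0$.* Use induction on $m$, splitting at the index $j$ that attains the minimum in (16). Lemma 3(a) applies to $Q=V_{k_j}$ with
$$a=k_j^{-\alpha}\le c_0^{-n}k_j^\epsilon(\sigma/k_j)^n .$$
It gives $\|\mathcal D\|_X\le CC_2^{2m}\Pi(\mathbf k)$, which closes the induction if $C_2$ is large. ∎

For small $\delta>0$, split the potential as
$$V_{lo}=\sum_{k\le\delta N}V_k,\qquad Q=V-V_{lo}.$$
Then
$$|Q|\le U,\qquad|Q|\lesssim(\delta N)^{-\alpha}W. \tag{18}$$
Define $R=\sum_{m\ge0}R_\chi(-V_{lo}R_\chi)^m$. By Proposition 9 there is $\delta_0>0$, independent of $N$, such that this series converges in $X_N$ for $\delta\le\delta_0$. No smallness of $V$ is needed. The kernel $R$ is symmetric in $(x,y)$, vanishes for $\lambda\notin[N/4,4N]$, and satisfies
$$\|R\|_X\lesssim1,\qquad\|R-R_\chi\|_X\lesssim\delta^\epsilon. \tag{19}$$

By (F1) and (4), after decreasing $\delta_0$, the series also converges in the norm of operators $L^q\to L^{q'}$. This operator agrees with the kernel on $L^1\cap L^q$, as each term does. We obtain $\|R(\lambda)\|_{q\to q'}\lesssim N^{-2/(n+1)}$ for all $\lambda$, and
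$$R(\lambda)f=R_0(\lambda)\big(f-V_{lo}R(\lambda)f\big)\qquad(f\in L^q,\ N/2\le\lambda\le2N). \tag{20}$$

## 6. The full resolvent

From now on, constants may depend on $V$.

**Theorem 10.** *Let $V$ be admissible. For every $N$ there is $K_N\in X_N$ such that $K_N(\lambda)=R_V(\lambda)$ on $C_c^\infty$ for $\lambda\in[N/2,2N]$. The norms $\|K_N\|_{X_N}$ are bounded for $N\ge N_0$, for any $N_0>0$. If zero is regular, they are bounded for all $N$.*

The proof uses two lemmas. The first turns an approximate resolvent into the true one.

**Lemma 11.** *Let $\tilde R,P\in X_N$, and suppose $\tilde R=R$ for $\lambda$ in an interval $\mathcal I\subset[N/2,2N]$. Suppose that*
$$E=\tilde R-P-\tilde RQP$$
*satisfies $[E]_Q\le\frac12$. Then $R_V$ agrees on $\mathcal I$ with a kernel $K\in X_N$ whose norm is bounded in terms of $\delta$, $\|\tilde R\|_X$ and $\|P\|_X$.*

*Proof.* We have $(I+Q\tilde R)(I-QP)=I+QE$. Put
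$$K=\tilde R(I-QP)\sum_{m\ge0}(-QE)^m .$$
By Lemma 3 and (18), $K\in X_N$ with the stated bound, and $K=\tilde R-\tilde RQK$.

Let $\lambda\in\mathcal I$, $f\in C_c^\infty$ and $u=K(\lambda)f$. Then $|u|\lesssim\langle x\rangle^{-\gamma}$. So $u\in Y$ and $Qu\in L^1\cap L^{n/2}\subset L^q$. From $u=R(\lambda)(f-Qu)$ and (20) we get $u=R_0(\lambda)(f-Vu)$. By (F2), $u=R_V(\lambda)f$. ∎

The second lemma supplies an approximate resolvent at a fixed energy.

**Lemma 12.** *Let $(\Gamma,Q_0,U_0)$ be either*

*(a) $((-\Delta)^{-1},V,U)$, with zero regular, or*

*(b) $(R(\lambda_0),Q,|Q|)$, with $N$, $\delta\le\delta_0$ and $\lambda_0\in[N/2,2N]$ fixed.*

*Then there is a bounded, compactly supported kernel $P$, independent of $\lambda$ and real in case (a), such that $[\Gamma-P-\Gamma Q_0P]_{U_0}\le\frac18$.*

*Proof.* The kernel $\Gamma$ is symmetric, $|Q_0|\le U_0\le U$, and $U_0(z)|\Gamma(z,y)|\le Ch(z,y)$. Let $\Gamma_\rho=1_{D_\rho}\Gamma$. By (6), $[\Gamma-\Gamma_\rho]_{U_0}\to0$.

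*Step 1: compactness.* By (6), $Q_0\Gamma$ is the norm limit on $L^1$ of the operators $1_{\Omega_\rho}Q_0\Gamma_\rho$. These have bounded, compactly supported kernels, so their cubes factor through Hilbert–Schmidt operators. Thus $(Q_0\Gamma)^3$ is compact, and the Fredholm alternative holds for $I+Q_0\Gamma$ on $L^1$.

*Step 2: a pointwise bound.* Suppose $f\in L^1$ and $(I+Q_0\Gamma)f=Q_0u_0$, with $u_0$ bounded and compactly supported. We claim that $|f|\le C|Q_0|$.

Choose $\rho$ so that $\Gamma'=\Gamma-\Gamma_\rho$ has $[\Gamma']_{U_0}\le\frac12$. Then $(I+Q_0\Gamma')f=Q_0u_1$, where $u_1=u_0-\Gamma_\rho f$ is bounded and compactly supported. Hence $f=Q_0\sum_j(-\Gamma'Q_0)^ju_1$. The sum converges in $L^\infty$, which proves the claim. In particular, $\Gamma f$ is bounded.

*Step 3: invertibility.* If $u_0=0$, then $f\in L^1\cap L^{n/2}$, and $u=-\Gamma f$ is bounded with $f=Q_0u$. In case (a), $u\in L^{2n/(n-2)}$ solves $-\Delta u+Vu=0$. In case (b), $u\in L^{q'}\cap L^\infty$, and (20) gives $u=-R_0(\lambda_0)Vu$. By regularity of zero or by (F2), respectively, $u=0$. So $f=0$, and $I+Q_0\Gamma$ is invertible on $L^1$. Its transpose $I+\Gamma Q_0$ is then invertible on $L^\infty$.

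*Step 4: the kernel $P$.* Let $\Theta=(I+Q_0\Gamma)^{-1}Q_0$, acting on bounded, compactly supported functions $u_0$. By Step 2, $u=u_0-\Gamma\Theta u_0$ is bounded. It satisfies $\Theta u_0=Q_0u$ and $(I+\Gamma Q_0)u=u_0$. So $\Theta=Q_0(I+\Gamma Q_0)^{-1}$, which shows that $\Theta$ equals its transpose. Put
$$P=\Gamma_\rho-\Gamma_\rho\Theta\Gamma_\rho .$$
This operator maps $L^1$ to $L^\infty$. Its kernel is bounded, symmetric and compactly supported.

As $\rho\to\infty$, we have $U_0P\to U_0\Gamma(I+Q_0\Gamma)^{-1}$ and $Q_0P\to Q_0\Gamma(I+Q_0\Gamma)^{-1}$ in operator norm on $L^1$. Hence
$$U_0(\Gamma-P-\Gamma Q_0P)\to0\qquad\text{and}\qquad U_0(\Gamma-P-PQ_0\Gamma)\to0$$
in that norm. These two operator norms are the two quantities in the definition of $[\Gamma-P-\Gamma Q_0P]_{U_0}$. ∎

With this $P$, the error in Lemma 11 is
$$E=(\tilde R-\Gamma)(I-QP)+\Gamma(Q_0-Q)P+(\Gamma-P-\Gamma Q_0P).$$
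Since $|Q|\le U_0$, it follows that
$$[E]_Q\le[\tilde R-\Gamma]_Q\,\big(1+[P]_{U_0}\big)+[\Gamma(Q_0-Q)P]_Q+\tfrac18. \tag{21}$$

**Proof of Theorem 10.** We treat small, large and intermediate $N$ in turn. If zero is not regular, take $\delta=\delta_0$ and omit the first step.

*Small $N$.* Take $\Gamma$ and $P$ from Lemma 12(a). They do not depend on $N$ or $\delta$. Both are real and $O(|v|^{2-n})$, so they are bounded in $X_N$ uniformly in $N$. Put
$$\tilde R=R+(1-\chi(\lambda/N))\Gamma .$$
This equals $R$ on $[N/2,2N]$, is uniformly bounded in $X_N$, and satisfies
$$\tilde R-\Gamma=(R-R_\chi)+\chi(\lambda/N)\big(R_0(\lambda)-\Gamma\big).$$

The kernel of $R_0(\lambda)$ is $|v|^{2-n}a(\lambda|v|)$. The expansion of the Hankel function at $0$ gives $(u\partial_u)^j(a(u)-a(0))=O(u)$ for $u\le4$. Together with (19), this shows that for $N\le1$ and $|v|\le N^{-1/2}$,
$$|\tilde R-\Gamma|_0\lesssim(\delta^\epsilon+N^{1/2})|v|^{2-n}.$$
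For $|v|>N^{-1/2}$ we use $|\tilde R-\Gamma|_0\lesssim g$. By (18),
$$[\tilde R-\Gamma]_Q\le C(\delta^\epsilon+N^{1/2})+C\delta^{-\alpha}\sup_y\int_{|z-y|>N^{-1/2}}h(z,y)\,dz,$$
with $C$ independent of $\delta$ and $N$. The last term tends to $0$ as $N\to0$, by (5).

Also $|\Gamma V_{lo}P|\lesssim\|V_{lo}\|_{n/2,1}|v|^{2-n}$, and $\|V_{lo}\|_{n/2,1}\to0$ as $N\to0$ by dominated convergence.

Now fix $\delta\le\delta_0$ with $C\delta^\epsilon(1+[P]_U)\le\frac18$. By (21), $[E]_Q\le\frac12$ for all small $N$. Lemma 11 gives $K_N$ with a uniform bound. We keep this $\delta$ from now on.

*Large $N$.* Take $\tilde R=P=R$, so that $E=-RQR$. It suffices to show that $[RQR]_Q\to0$ as $N\to\infty$. By symmetry,
$$[RQR]_Q=\sup_y\int|Q(x)|\,|RQR|_0(x,y)\,dx .$$
Let $B(\lambda;z,y)=1_{D_\rho}(z,y)1_{\Omega_\rho}(z)R(\lambda;z,y)$ and $A=RQB$. Since $|Q(z)||R|_0(z,y)\lesssim h(z,y)$, (6) gives
$$[RQR]_Q\le o_{\rho\to\infty}(1)+\sup_y\int_{\Omega_\rho}|Q(x)|\,|A|_0(x,y)\,dx,$$
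uniformly in $N$. By Cauchy–Schwarz and Plancherel,
$$|A|_0\le|A|_S+CS^{1/2}\|A\|_{L^2_\lambda}.$$

For $S,N\ge1$, (8) gives $|A|_S\lesssim S^{-\gamma}(N^\alpha+g)$. On $\Omega_\rho$ we have $|Q|\le C_\rho N^{-\alpha}$. So the term $|A|_S$ contributes at most $C_\rho S^{-\gamma}$.

For the other term, note that $|Q(z)B(\lambda;z,y)|\le C_\rho1_{\Omega_\rho}(z)$. The $L^q\to L^{q'}$ bound for $R$ then gives $\|A(\lambda;\cdot,y)\|_{L^2(\Omega_\rho)}\le C_\rho N^{-2/(n+1)}$. Since $A$ vanishes for $\lambda\notin[N/4,4N]$, we conclude that
$$[RQR]_Q\le o_{\rho\to\infty}(1)+C_\rho S^{-\gamma}+C_\rho S^{1/2}N^{\frac12-\alpha-\frac2{n+1}} .$$
The exponent of $N$ is negative because $\alpha\ge\frac12$. Let $N\to\infty$, then $S\to\infty$, then $\rho\to\infty$. Lemma 11 now gives $K_N$ with a uniform bound for all large $N$.

*Intermediate $N$.* Only finitely many $N$ remain, so it suffices to construct $K_N\in X_N$ for each fixed $N$. Let $\lambda_0\in[N/2,2N]$, and take $\Gamma$ and $P$ from Lemma 12(b). Both lie in $X_N$. Let $\chi_0\in C_c^\infty(\mathbb R)$ be real and equal to $1$ near $0$. For $\eta>0$ put
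$$\tilde R=\Gamma+\chi_0\big((\lambda-\lambda_0)/\eta\big)(R-\Gamma)\in X_N .$$

By scaling,
$$\big|\chi_0((\lambda-\lambda_0)/\eta)\,(e^{i\lambda s}-e^{i\lambda_0s})\big|_0\lesssim\min(1,\eta|s|).$$
Therefore, for $S\ge1$ and with constants depending on $N$,
$$|\tilde R-\Gamma|_0\lesssim\eta S|R|_0+|R|_S\lesssim\eta Sg+\min\big(g,\ S^{-\gamma}(1+g)\big).$$
The Schur norm of the last term tends to $0$ as $S\to\infty$. To see this, use $1\le C_\rho g$ for $|v|\le\rho$, and (5) for $|v|>\rho$. Hence $[\tilde R-\Gamma]_Q\to0$ as $\eta\to0$.

By (21) and Lemma 11, $R_V$ agrees with an element of $X_N$ on a neighborhood of $\lambda_0$ in $[N/2,2N]$. A finite real smooth partition of unity in $\lambda$ gives $K_N$. ∎

## 7. Proof of Theorem 1

Fix $x,y$ and write $\operatorname{Im}K_N(\lambda;x,y)=\int e^{i\lambda s}d\mu_N(s)$. By Theorem 10,
$$|\mu_N|(\mathbb R)\lesssim N^{n-2},\qquad|\mu_N|(\{|s|\ge S\})\lesssim\tau_S(x-y). \tag{22}$$
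By (3), the kernel of $e^{-itH}\varphi(\sqrt H/N)P_{ac}$ is
$$\mathcal K_N=\frac2\pi\int I_N(s)\,d\mu_N(s),\qquad I_N(s)=\int e^{-it\lambda^2+i\lambda s}\,\lambda\,\varphi(\lambda/N)\,d\lambda .$$

If $N^2|t|\le1$, use $|I_N|\lesssim N^2$. This gives $|\mathcal K_N|\lesssim N^n$, and these terms sum to $O(|t|^{-n/2})$.

Suppose $N^2|t|>1$, and let $S_N=N|t|/2$. Van der Corput's lemma gives $|I_N(s)|\lesssim N|t|^{-1/2}$ for all $s$. If $|s|\le S_N$, the derivative of the phase has modulus at least $N|t|/2$, and integration by parts gives $|I_N(s)|\lesssim N^2(N^2|t|)^{-n}$. Since $1+\alpha=\gamma$,
$$N|t|^{-1/2}\cdot N^\alpha S_N^{-\gamma}\sim|t|^{-n/2}.$$
Thus (22) yields
$$|\mathcal K_N|\lesssim|t|^{-n/2}\Big(\frac1{N^2|t|}+\Lambda\Big(\frac{|x-y|}{S_N}\Big)+c(S_N)\Big).$$
By (5), the sum of the bracket over dyadic $N>|t|^{-1/2}$ is bounded uniformly in $t,x,y$. Since $\sum_N\varphi(\sqrt H/N)P_{ac}=P_{ac}$ strongly on $L^2$, this proves (1).

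For (2), the corresponding $\lambda$-integral is $O(N^2\langle N(t+s)\rangle^{-n})$. The first bound in (22) then gives $O(N^n)$ for the kernel. If $N|t|\ge1$, using (22) with $S=|t|/2$ gives
$$O\big(N^n(N|t|)^{-n}+N^{2+\alpha}|t|^{-\gamma}\big)=O\big(N^n(N|t|)^{-\gamma}\big).$$

The statements with no assumption at zero involve only $N\ge N_0$. They follow in the same way, since the extra amplitude factor $\Psi(\lambda^2)$ does not affect the bounds on $I_N$. ∎
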